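\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{mcor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfC}{\mathsf{C}}
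\newcommand{\sfP}{\mathsf{P}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title{Three boundary divisors in the K-moduli of quartic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abban, Cheltsov, Kasprzyk, Liu and Petracci found a $42$-dimensional family of K-polystable limits of quartic $3$-folds that are not $(2,4)$-complete intersections in $\PP(1^5,2)$. Its members are complete intersections in $\PP(1^5,2^2)$. We prove three further facts about the $45$-dimensional K-moduli space of quartic $3$-folds: (i)~it contains three prime divisors whose general members are K-stable, have Gorenstein index $1$, $2$ and $3$, and are not weighted complete intersections of any type; (ii)~the first of these divisors is the bijective image of an explicit GIT quotient of a space of binary forms; (iii)~every K-polystable limit with canonical singularities is either a $(2,4)$-complete intersection or a point of this divisor.
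\end{abstract}

\maketitle

%-------------------------------------------------------------------------------
\section{Introduction}
%-------------------------------------------------------------------------------
In this paper a \emph{Fano variety} is a complex projective variety with klt singularities and ample anticanonical class. The K-polystable Fano varieties of given dimension and volume are the closed points of a projective scheme, the \emph{K-moduli space}; see~\cite{Xu}. Few of these spaces are known explicitly, and the case of hypersurfaces is Problem~7 in~\cite{XZ}. For cubic $3$-folds one recovers the GIT quotient~\cite{LiuXu}. We study quartic $3$-folds, where the answer is quite different.

\subsection{Limits of quartic $3$-folds}
Let $M$ be the closure of the locus of smooth quartic $3$-folds in the K-moduli space $M^{\mathrm{Kps}}_{3,4}$. It is irreducible of dimension $45$. Quartics, and the double quadrics to which they degenerate, are $(2,4)$-complete intersections in $\PP(1^5,2)$. The main theorem of Abban, Cheltsov, Kasprzyk, Liu and Petracci~\cite{ACKLP} says that $M$ has other points. Their examples are $(2,2,4)$-complete intersections in $\PP(1^5,2^2)$. These have non-canonical singularities of Gorenstein index $2$, and they fill a closed subset of dimension $42$. The same paper ends with the expectation that the members of a certain $18$-dimensional locus in $M$ are not weighted complete intersections at all.

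We show that limits which are not weighted complete intersections occur already in codimension one, and in three different ways.

\begin{mthm}[{cf.\ Theorems~\ref{thm:Gor} and~\ref{thm:nonGor}}]\label{thm:A}
For each $r\in\{1,2,3\}$ there is a prime divisor $\sD_r\subset M$ whose general member is a K-stable Fano $3$-fold of Gorenstein index $r$ that is not a weighted complete intersection.
\end{mthm}

\begin{mcor}
The closure in $M$ of the locus of Fano $3$-folds that are not weighted complete intersections has dimension $44$, the largest possible.
\end{mcor}

We describe the divisor $\sD_1$ completely. Let $V_d$ be the space of binary forms of degree $d$, and put
\[
\bV=V_2\oplus V_5\oplus V_6\oplus V_8\oplus V_9\oplus V_{12}.
\]
Let $\PP(\bV)$ be the weighted projective space in which $V_d$ has weight $d$. Each $g\in\bV$ defines a Fano $3$-fold $X_g$ with canonical Gorenstein singularities, by equation~\eqref{eq:Xg} below.

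\begin{mthm}[{cf.\ Theorem~\ref{thm:Gor} and Proposition~\ref{prop:canonical}}]\label{thm:B}
The $3$-fold $X_g$ is K-stable, K-polystable or K-semistable exactly when $g$ is stable, polystable or semistable for $\SL_2$. The resulting morphism $\PP(\bV)/\!\!/\SL_2\to M$ is injective with image $\sD_1$, and no member of $\sD_1$ is a weighted complete intersection. Every member of $M\smallsetminus\sD_1$ with canonical singularities is a $(2,4)$-complete intersection in $\PP(1^5,2)$.
\end{mthm}

So $\sD_1$ is the full list of examples with canonical singularities for the main theorem of~\cite{ACKLP}. It contains the $18$-dimensional locus mentioned above, which confirms the expectation stated there (Remark~\ref{rmk:Xu}). We do not classify the non-canonical members of $M$; see~\S\ref{sec:further}.

\subsection{Degenerations of quartic $3$-folds over cubic scrolls}\label{sec:equations}
For $r=1,2,3$ let $\sfP_r$ be the bigraded polynomial ring in $s,t$, of bidegree $(0,1)$, and in the five variables below. Let $\Phi_r\in\sfP_r$ be the element in the last column.
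\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|}
\hline
r&\text{variables}&\text{bidegrees}&\Phi_r\\ \hline\hline
1&e,\ w,\ u,\ y,\ z&(1,-3),\ (1,0),\ (2,-2),\ (3,-3),\ (4,0)&y^2-u^3-e^2z\\ \hline
2&f,\ l,\ p_1,\ p_2,\ p_3&(1,-2),\ (1,-1),\ (2,0),\ (2,0),\ (2,0)&fsp_1+ftp_2+lp_3\\ \hline
3&f,\ l,\ j,\ p,\ q&(1,-2),\ (1,-1),\ (2,-1),\ (2,0),\ (3,0)&j^2-l^2p-fq\\ \hline
\end{array}
\]
Put $\sfA_r=\bigoplus_{m\geq0}(\sfP_r/\Phi_r)_{(m,0)}$. All our examples have the form
\begin{equation}\label{eq:X}
X=\Proj \sfA_r/(\Psi),\qquad \Psi\in\sfA_r\text{ of degree }4.
\end{equation}
The anticanonical image of $X$ is the cone over a twisted cubic if $r=1$, and the smooth cubic scroll if $r=2,3$. For $r=1$ and $g=(g_2,g_5,g_6,g_8,g_9,g_{12})\in\bV$ we use $\Psi$ to eliminate $z$, and we let $X_g$ be given by
\begin{equation}\label{eq:Xg}
y^2=u^3+e^2\big(w^4+g_2w^2u+g_5ewu+g_6e^2w^2+g_8e^2u+g_9e^3w+g_{12}e^4\big),
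\end{equation}
where $g_d=g_d(s,t)$. On the chart $e=1$ this is the versal deformation of the $E_6$ singularity, with binary forms as parameters.

\subsection{Overview of the proof}
The equations $\Phi_r=0$ come from classical syzygies among covariants of binary forms. Popov's contraction~\cite{Popov} therefore exhibits $\Proj\sfA_r$ as a degeneration of $\PP^4$, and $X$ as a degeneration of quartics. This is done in~\S\ref{sec:smoothing}.

In~\S\ref{sec:Gor} we view $X_g$ as a double cover of a toric variety. We bound the $\beta$-invariant of an arbitrary valuation using bases compatible with two filtrations, an idea of Abban and Zhuang~\cite{AZ}. A base change adapted to the valuation reduces the bound to a statement about plane curve singularities adjacent to $E_6$. This works for every $g$.

In~\S\ref{sec:nonGor} we treat $r=2,3$. After one blow-up $X$ becomes a conic bundle, and we apply the adjunction of~\cite{AZ}. Away from the exceptional divisor our flags are modelled on those of~\cite[\S3]{ACKLP}. In~\S\ref{sec:moduli} we classify the canonical limits.

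\subsection{Connection to earlier constructions}
The divisor $\sD_1$ is a $3$-dimensional counterpart of the unigonal divisor in the moduli of quartic surfaces, which Shah~\cite{Shah} obtained from the tangent developable of a twisted cubic. Ascher, DeVleming and Liu~\cite{ADL} realised that divisor in K-moduli of pairs by means of a degeneration $X_u$ of $\PP^3$. As abstract varieties, the $X_g$ belong to the family $X_4$ in Jahnke and Radloff's list~\cite{JR} of Gorenstein Fano $3$-folds with anticanonical base points. K-polystable limits of hypersurfaces inside weighted projective degenerations of $\PP^n$ are constructed in~\cite{DLT}; those limits are weighted hypersurfaces.

\subsection*{Notation and conventions}
Weighted complete intersections are well formed, as usual: they meet the singular locus of the ambient space in codimension at least two. \emph{Smoothable} means $\QQ$-Gorenstein smoothable. A \emph{divisorial valuation} is a positive rational multiple of the order along a prime divisor on a birational model. We write $A(v)$ for its log discrepancy, $S(v)=S(L;v)$ for its expected vanishing order on a polarisation $L$, and $\beta(v)=A(v)-S(v)$ when $L$ is the log anticanonical class. The infimum of $A/S$ over all $v$ is $\delta$, and the infimum over those whose centre contains $x$ is $\delta_x$.

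We use the valuative criterion of Fujita and Li~\cite{Fujita,Li,Xu}. A log Fano pair is K-semistable if and only if $\beta\geq0$, and K-stable if and only if $\beta>0$. It is K-polystable if $\beta\geq 0$ and every $v$ with $\beta(v)=0$ is induced by a one-parameter group of automorphisms of the pair.

%-------------------------------------------------------------------------------
\section{The smoothings}\label{sec:smoothing}
%-------------------------------------------------------------------------------
\begin{prop}\label{prop:smoothing}
The graded ring $\sfA_r$ is a flat degeneration of the polynomial ring in five variables of degree one. If the scheme $X$ in~\eqref{eq:X} is a Fano $3$-fold, then it is smoothable to a quartic $3$-fold.
\end{prop}

\begin{proof}
Let $V$ be a representation of $\SL_2$. Write $\CC[V]=\bigoplus_k\mathrm{Cov}_k\otimes V_k$, where $\mathrm{Cov}_k$ is the space of covariants of order $k$. The increasing filtration by $k$ is multiplicative. By~\cite{Popov}, its associated graded ring is the subring $\bigoplus_k\mathrm{Cov}_k\otimes\CC[s,t]_k$ of $\mathrm{Cov}[s,t]$. Give a covariant of degree $m$ and order $k$ the bidegree $(m,-k)$. The Rees algebra is then a flat degeneration of $\CC[V]$, over $\CC[\varepsilon]$, to $\bigoplus_m\mathrm{Cov}[s,t]_{(m,0)}$. We use three classical rings of covariants~\cite{GY}.

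For $V=V_3\oplus V_0$, the generators are the cubic $e$, its Hessian $u$, their Jacobian $y$, the discriminant $z$, and the coordinate $w$ on $V_0$. After scaling, the only relation is $\Phi_1$. For $V=V_2\oplus V_1$, the generators are the two forms $f$ and $l$, their Jacobian $j$, the discriminant $p$ and the resultant $q$. The only relation is $\Phi_3$. This proves the first claim for $r=1,3$.

For $V=V_1^{\oplus3}$, the generators are the linear forms $l_1,l_2,l_3$ and their determinants $p_1,p_2,p_3$, with the relation $\sum l_ip_i=0$. Divide the Rees algebra by a lift of the linear element $tl_1-sl_2$, which is not a zero divisor in the special fibre. We get a flat degeneration of a polynomial ring in five variables. Its special fibre surjects onto $\sfA_2$ by $(l_1,l_2,l_3)\mapsto(fs,ft,l)$. The surjection is an isomorphism, since $\sfA_2$ has Hilbert series
\[
\frac{(1+2T)-T^3(2+T)}{(1-T)^3(1-T^2)^3}=\frac{1}{(1-T)^5}.
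\]

Now lift $\Psi$ to the total ring. By adding a multiple of $\varepsilon$ we can arrange that the lift defines a smooth quartic at $\varepsilon=1$. As $\sfA_r$ is a domain, we obtain a flat family $\mathcal X$ near $\varepsilon=0$, with special fibre $X$ and general fibre a smooth quartic. The total space is normal. The classes $-K_{\mathcal X}$ and $\cO(1)$ agree on the generic fibre, and the fibres are integral. Hence $K_{\mathcal X}$ is $\QQ$-Cartier.
\end{proof}

We will rule out weighted complete intersections with the following observation.

\begin{lemma}\label{lem:wci}
Let $X$ be a Fano $3$-fold with $h^0(-K_X)=5$ whose anticanonical image is a surface of degree $3$. Suppose that $-K_X\not\sim kD$ for every $\QQ$-Cartier Weil divisor $D$ and every $k\geq2$. Then $X$ is not a weighted complete intersection.
\end{lemma}

\begin{proof}
Suppose that it is, with coordinate ring $R$. Then $R$ is Cohen--Macaulay, and it is regular in codimension one by well-formedness. So $R$ is the section ring of an ample Weil divisor $D$, and $-K_X\sim kD$ by adjunction. Thus $k=1$, and the anticanonical ring is a complete intersection. The three quadrics through the anticanonical image are part of a minimal system of relations, so they form a regular sequence. This is absurd, because they vanish in codimension two.
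\end{proof}

%-------------------------------------------------------------------------------
\section{The Gorenstein family}\label{sec:Gor}
%-------------------------------------------------------------------------------
\subsection{Statement}
For $g\in\bV$ and $\xi\in\PP^1$ put $\mu_\xi(g)=\min_d\frac1d\ord_\xi g_d$. By the Hilbert--Mumford criterion, $g$ is semistable if and only if $\mu_\xi(g)\leq\frac12$ for all $\xi$, and stable if and only if these inequalities are strict. It is polystable but not stable if and only if it is non-zero and fixed by a maximal torus of $\SL_2$.

\begin{theorem}\label{thm:Gor}
Let $g,g'\in\bV$. Then:
\begin{enumerate}
\item\label{G1} $X_g$ is a canonical Gorenstein Fano $3$-fold, smoothable to a quartic $3$-fold;
\item\label{G2} $X_g$ is not a weighted complete intersection;
\item\label{G3} $X_g\cong X_{g'}$ if and only if $g'\in\GL_2\cdot g$;
\item\label{G4} $X_g$ is K-stable, K-polystable or K-semistable if and only if $g$ is stable, polystable or semistable, respectively.
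\end{enumerate}
\end{theorem}

\subsection{The models and their isomorphisms}
Equation~\eqref{eq:Xg} defines a hypersurface $\tX_g$ in a $\PP(1,1,2,3)$-bundle over $\PP^1_{s,t}$. It avoids the singular locus of the bundle. Let $L$ be the class of bidegree $(1,0)$.

\begin{proof}[Proof of Theorem~\ref{thm:Gor}\eqref{G1}]
The fibres of $\tX_g\to\PP^1$ have Du Val singularities. Indeed, where $e\neq0$ they are members of the versal family of $E_6$, and the only singular point on $e=0$ is the $A_2$ point $e=u=y=0$. So $\tX_g$ is Gorenstein and canonical, and $-K_{\tX_g}\sim L$ by adjunction. The bigraded ring defined by~\eqref{eq:Xg} is normal, and its irrelevant locus has codimension two, so its part of bidegree $(m,0)$ is $H^0(\tX_g,mL)$. These sections define a morphism $\tX_g\to X_g$ that contracts only the curve $e=u=y=0$, along which $w$ trivialises $L$. Hence $X_g$ is a canonical Gorenstein Fano $3$-fold, and Proposition~\ref{prop:smoothing} applies.
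\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gor}\eqref{G2}]
The sections $es^3,es^2t,est^2,et^3,w$ map $X_g$ onto the cone over a twisted cubic. Their base curve $e=w=0$ lies in the smooth locus. It has anticanonical degree $1$, since $y/u$ has bidegree $(1,-1)$ and is a unit along it. Apply Lemma~\ref{lem:wci}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gor}\eqref{G3}]
The rulings of the cone define a map $X_g\dashrightarrow\PP^1$ whose normalised graph is $\tX_g$. So $X_g$ determines $\tX_g\to\PP^1$ and its relative anticanonical algebra. Once $s,t$ are chosen, the generators $e,w,u,y$ are determined up to scalars. For $u$ and $y$ this is the uniqueness of the short Weierstrass form. The generator $e$ spans the summand $\cO(3)$ of the degree one part $\cO(3)\oplus\cO$. Finally $w$ is fixed by the absence of a term $e^3w^3$. A rescaling that preserves the shape of~\eqref{eq:Xg} can be normalised to fix $e$. It then scales $(w,u)$ by $(\lambda^3,\lambda^4)$ for some $\lambda$, so it acts on $g$ as a scalar matrix in $\GL_2$. The converse is clear.
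\end{proof}

\subsection{K-stability of the models}\label{sec:Kgor}
The quotient of $X_g$ by $y\mapsto-y$ is the toric $3$-fold
\[
Z=\Proj\bigoplus_m\CC[s,t,e,w,u]_{(m,0)}.
\]
The branch divisor is $B=\{b=0\}$, where $b$ is the right-hand side of~\eqref{eq:Xg}. By~\cite{LZ,Zhuang}, the $3$-fold $X_g$ is K-semistable or K-polystable if and only if $(Z,\frac12B)$ is. In this subsection $\beta$ refers to this pair.

The space $H^0(Z,mL)$ has the monomial basis $s^it^je^aw^cu^d$ with $a+c+2d=m$ and $i+j=3a+2d$. As $m\to\infty$, the point $\frac1m(a,c,2d)$ becomes distributed on the standard triangle with an affine density, whose values at the vertices are proportional to $3,0,1$. Its mean is $(\frac7{16},\frac4{16},\frac5{16})$. So the mean exponents, divided by $m$, tend to
\begin{equation}\label{eq:means}
\bar a=\tfrac7{16},\qquad \bar c=\tfrac14,\qquad \bar d=\tfrac5{32},\qquad \bar\jmath=\tfrac12(3\bar a+2\bar d)=\tfrac{13}{16}.
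\end{equation}
We first prove an estimate in the plane.

\begin{lemma}\label{lem:plane}
Let $B_0\subset\AA^2$ be the curve
\[
u^3+w^4+\gamma_2w^2u+\gamma_5wu+\gamma_6w^2+\gamma_8u+\gamma_9w+\gamma_{12}=0,
\]
and let $x\in\AA^2$. Assume that some $\gamma_d$ is non-zero or that $x$ is not the origin. Then there is $\eta>0$ with the following property. Let $P\in\CC[w,u]$ have leading monomial $w^cu^d$ for the lexicographic order with $u>w$. If $n>0$ satisfies $\frac cn\leq\frac14(1+\eta)$ and $\frac dn\leq\frac5{32}(1+\eta)$, then
$\big(\AA^2,\frac12B_0+\frac{1+\eta}{n}\{P=0\}\big)$ is klt at $x$.
\end{lemma}

\begin{proof}
We claim that there is a line $\ell=\{u=\lambda_1w+\lambda_0\}$ through $x$ such that $(\AA^2,\frac23B_0-\frac18\ell)$ has positive log discrepancies near $x$. If $B_0$ is singular at $x$, its type is a proper connected subdiagram of $E_6$ (see~\cite{Slodowy}), namely $A_k$ with $k\leq5$, $D_4$ or $D_5$. Except in type $D_5$, the log canonical threshold of $B_0$ at $x$ is at least $\frac23$, and any such line works. In type $D_5$ let $\ell$ be the double line of the tangent cone. It has the required form because $u^3$ occurs in the cubic part of the equation at $x$. The minimal log resolution of $B_0$ has three exceptional curves, for which $(A,\ord B_0,\ord\ell)$ equals $(2,3,1)$, $(3,4,2)$ and $(5,8,3)$. Their log discrepancies for our pair are $\frac18$, $\frac7{12}$ and $\frac1{24}$. The claim follows.

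By continuity there is $\theta\in(\frac14,1)$ such that
\[
\Delta_1=\tfrac{1}{2(1-\theta)}B_0-\tfrac{3\theta}{8(1-\theta)}\ell
\]
also has positive log discrepancies near $x$. Choose $\eta>0$ with $(1+\eta)^2<4\theta$, and put
\[
\Delta_2=\tfrac38\ell+\tfrac{1+\eta}{\theta n}\{P=0\}.
\]
Choose positive weights for which $u$ and $w^cu^d$ are the only terms of highest weight in the equations of $\ell$ and $P$. The corresponding one-parameter group moves $x$ to the origin, and degenerates $\Delta_2$ to
\[
\tfrac{(1+\eta)c}{\theta n}\{w=0\}+\Big(\tfrac38+\tfrac{(1+\eta)d}{\theta n}\Big)\{u=0\}.
\]
Both coefficients are less than $1$. Being klt is open in families, so $(\AA^2,\Delta_2)$ is klt at $x$. The boundary in the statement is $(1-\theta)\Delta_1+\theta\Delta_2$.
\end{proof}

We now regard $t,w,u$ as coordinates on the chart $\{s=e=1\}\cong\AA^3$ of $Z$, and we write $\mu$ for $\mu_\xi(g)$ at the point $t=0$. For $\nu\in\QQ$ let $v_\nu$ be the monomial valuation with weights $(1,3\nu,4\nu)$ in $(t,w,u)$. If $0\leq\nu\leq\mu$, then $v_\nu(b)=12\nu$, and~\eqref{eq:means} gives
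\begin{equation}\label{eq:vnu}
\beta(v_\nu)=(1+7\nu-6\nu)-(\bar\jmath+3\nu\bar c+4\nu\bar d)=\tfrac3{16}(1-2\nu).
\end{equation}
The next result compares an arbitrary valuation with these.

\begin{prop}\label{prop:beta}
Let $g\neq0$ and let $v$ be a divisorial valuation on $Z$.
\begin{enumerate}
\item\label{b1} Suppose that $v(t)=1$, and put $\nu=\min\{\mu,\frac13v(w),\frac14v(u)\}$, which may be negative. Then $\beta(v)\geq\frac3{16}(1-2\nu)$, and equality forces $v=v_\nu$.
\item\label{b2} If $v$ is trivial on $\CC(t)$, then $\beta(v)>0$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of~\eqref{b1}]
Choose $k\geq1$ with $k\nu\in\ZZ$. Define a generically finite map $\psi\colon\AA^3_{\tau,w',u'}\dashrightarrow Z$ by
\[
t=\tau^k,\qquad w=t^{3\nu}w',\qquad u=t^{4\nu}u',
\]
and extend $v$ to a valuation $v'$ on this $\AA^3$. By the choice of $\nu$, it has a centre, contained in the plane $\Pi=\{\tau=0\}$. Since $\nu\leq\mu$, we have $b=t^{12\nu}b'$ for a polynomial $b'$, and $b'$ cuts out on $\Pi$ a curve $B_0$ as in Lemma~\ref{lem:plane}. If $\nu=\mu$, then some $\gamma_d$ is non-zero. If $\nu<\mu$, then $v'(w')=0$ or $v'(u')=0$. In both cases the centre of $v'$ contains a closed point $x$ to which Lemma~\ref{lem:plane} applies. Let $\eta$ be as in that lemma.

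Order the monomials $t^jw^cu^d$ as follows: the smallest value of $v_\nu$ comes first, then the largest $d$, then the largest $c$. Initial monomials for this order are multiplicative. Two filtrations of a vector space have a common adapted basis. So $H^0(Z,mL)$ has a basis adapted to $v$ whose elements have distinct initial monomials. Let $P$ be the product of its elements, put $n=m\,h^0(Z,mL)$, and let $D_m=\frac1n\{P=0\}$. Then $v(D_m)\to S(v)$. The initial monomial $t^{nj_m}w^{nc_m}u^{nd_m}$ of $P$ is the product of all monomials in $H^0(Z,mL)$, so $(j_m,c_m,d_m)\to(\bar\jmath,\bar c,\bar d)$. Hence
\[
P=t^{n(j_m+3\nu c_m+4\nu d_m)}P',
\]
where $P'$ is a polynomial whose restriction to $\Pi$ has leading monomial $w'^{\,nc_m}u'^{\,nd_m}$.

The $\QQ$-form $\Omega=b^{-1/2}P^{-1/n}\,dt\wedge dw\wedge du$ has divisor $-\frac12B-D_m$ on $Z$. Indeed, the toric boundary has bidegree $(4,-3)=\frac12(6,-6)+(1,0)$. Its pull-back is
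\[
\psi^*\Omega=k\,t^{\kappa_m}\,\frac{d\tau\wedge dw'\wedge du'}{\tau\, b'^{1/2}P'^{1/n}},\qquad
\kappa_m=1+\nu-j_m-3\nu c_m-4\nu d_m,
\]
and $\kappa_m\to\frac3{16}(1-2\nu)$. Log discrepancies are preserved by crepant generically finite pull-back, so
\begin{equation}\label{eq:identity}
A_{Z,\frac12B}(v)-v(D_m)=\kappa_m\,v(t)+A'-\tfrac1nv'(P'),
\end{equation}
where $A'$ is the log discrepancy of $v'$ for $(\AA^3,\Pi+\frac12\{b'=0\})$. For large $m$, Lemma~\ref{lem:plane} and inversion of adjunction~\cite[Theorem~5.50]{KM} show that
\[
\big(\AA^3,\ \Pi+\tfrac12\{b'=0\}+\tfrac{1+\eta}{n}\{P'=0\}\big)
\]
is plt at $x$. Thus $\frac1nv'(P')\leq A'/(1+\eta)$. Moreover $A'\geq0$, with equality only if $v'$ is proportional to $\ord_\Pi$, in which case $v=v_\nu$. Letting $m\to\infty$ in~\eqref{eq:identity} gives
\[
\beta(v)\geq\tfrac3{16}(1-2\nu)+\tfrac{\eta}{1+\eta}A'.\qedhere
\]
\end{proof}

\begin{proof}[Proof of~\eqref{b2}]
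We may assume that $v=\ord_G$ for a prime divisor $G$ on a smooth model that maps to $\PP^1$. After translating $t$, we may also assume that $t=0$ is a general point of $\PP^1$. Put $\nu_0=\min\{\frac13v(w),\frac14v(u)\}$.

If $\nu_0\geq0$, then $v$ has a centre on our chart, and this centre contains a point $x$ with $t=0$. Repeat the previous proof at $x$, with $\nu=\mu=0$ and $k=1$. Now $v(t)=0$, so~\eqref{eq:identity} gives $\beta(v)\geq\frac\eta{1+\eta}A'>0$.

Suppose that $\nu_0<0$. The fibre $F=\{t=0\}$ meets $G$ generically transversally. For rational $\varepsilon>0$ let $v^\varepsilon$ be the monomial valuation with weights $(1,\varepsilon)$ on $(G,F)$ at a generic point of $G\cap F$. As $F$ is general, $v^\varepsilon$ agrees with $v$ on $w$ and $u$, and $A(v^\varepsilon)=A(v)+\varepsilon$. Also $S(v^\varepsilon)\geq S(v)$. Applying~\eqref{b1} to $v^\varepsilon/\varepsilon$, we get $\beta(v)+\varepsilon\geq\beta(v^\varepsilon)\geq-\frac38\nu_0$. Let $\varepsilon\to0$.
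\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Gor}\eqref{G4}]
If $g$ is unstable, choose coordinates with $\mu>\frac12$. Then~\eqref{eq:vnu} is negative for $\frac12<\nu\leq\mu$.

Let $g$ be semistable. A divisorial valuation that is non-trivial on $\CC(t)$ satisfies $v(t)=1$ after scaling and a change of coordinates on $\PP^1$. By Proposition~\ref{prop:beta} we therefore have $\beta\geq0$. Equality requires $\mu=\frac12$ and $v=v_{1/2}$, whichever complementary coordinate $s$ we chose. So $X_g$ is K-semistable.

If $g$ is stable, equality never occurs, so $X_g$ is K-polystable. Its automorphism group is finite by the proof of~\eqref{G3}, so it is K-stable. If $g$ is polystable but not stable, we may assume that the diagonal torus fixes $g$. Then $\mu_\xi(g)=\frac12$ only at $s=0$ and $t=0$. The two corresponding valuations $v_{1/2}$ are induced by this torus. So $X_g$ is K-polystable and not K-stable.

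Finally, if $g$ is not polystable, a one-parameter subgroup of $\SL_2$ degenerates it to a polystable $g'$. Then $X_g$ specially degenerates to the K-semistable $3$-fold $X_{g'}$. The two are not isomorphic by~\eqref{G3}, so $X_g$ is not K-polystable.
\end{proof}

%-------------------------------------------------------------------------------
\section{The non-Gorenstein families}\label{sec:nonGor}
%-------------------------------------------------------------------------------
\subsection{Statement}
Throughout this section $r\in\{2,3\}$, $\alpha=1-\frac1r$, and $X$ is given by~\eqref{eq:X} with $\Psi$ general.

\begin{theorem}\label{thm:nonGor}
In this setting:
\begin{enumerate}
\item\label{N1} $X$ is a Fano $3$-fold of Gorenstein index $r$, smoothable to a quartic $3$-fold;
\item\label{N2} $X$ is not a weighted complete intersection;
\item\label{N3} these $3$-folds depend on at least $44$ moduli;
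\item\label{N4} $X$ is K-stable.
\end{enumerate}
\end{theorem}

\subsection{The models and their moduli}
The cubic scroll $W\cong\mathbb F_1$ has Cox ring $\CC[s,t,f,l]$. Its hyperplane class $H$ has bidegree $(1,0)$. Introduce a variable $\rho$ of bidegree $(0,0)$, and a third grading in which $s,t,f,l$ have weight $0$, the variables $\rho,p_i,j,p$ have weight $1$, and $q$ has weight $2$. This defines a $\PP^3$-bundle over $W$ if $r=2$, and a $\PP(1,1,1,2)$-bundle if $r=3$. Let $\hX$ be the subvariety cut out by the homogenisations of $\Phi_r$ and $\Psi$:
\begin{align*}
r=2:&\quad fsp_1+ftp_2+lp_3=0, && Q(p_1,p_2,p_3)+\rho\textstyle\sum a_ip_i+\rho^2a_0=0;\\
r=3:&\quad j^2=\rho l^2p+fq, && aq+a_5p^2+a_4jp+a_3j^2+\rho(a_2p+a_1j)+\rho^2a_0=0.
\end{align*}
Here $Q$ is a general quadratic form. The coefficients $a,a_i$ are general sections of globally generated line bundles on $W$, with $a\in H^0(W,H)$ and $a_5$ a constant. Let $\varphi\colon\hX\to W$ be the projection and put $E=\{\rho=0\}$. We also write $H$ for $\varphi^*H$. If $r=3$, let $\xi_0\in W$ be the point $f=a=0$.

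\begin{lemma}\label{lem:fibres}
The $3$-fold $\hX$ is smooth, except for one point of type $\frac12(1,1,1)$ when $r=3$. The pair $(\hX,E)$ is plt and $K_{\hX}+E\sim-H$. The fibres of $\varphi$ are reduced plane conics, except that for $r=3$ the fibre over $\xi_0$ consists of four distinct rulings of $\PP(1,1,1,2)$.
\end{lemma}

\begin{proof}
The first equation defines a quasi-smooth hypersurface, on which the second moves without base points. So $\hX$ is quasi-smooth by Bertini's theorem. So is $E$, because for $r=3$ it avoids the locus $j=f=q=0$ where $j^2=fq$ is singular. For $r=3$, the singular section $j=p=\rho=0$ of the bundle meets $\hX$ only over $\xi_0$. There the equations can be solved for $f$ and $a$, so $j,p,\rho$ are orbifold coordinates. The canonical class is given by adjunction.

Fix a point of $W$, with $f\neq0$ if $r=3$. The first equation defines a plane over it, and the second can cut out any conic. Conics of rank at most one have codimension three, so they do not occur for general $\Psi$. If $r=3$, $f=0$ and $a\neq0$, eliminating $q$ leaves the smooth conic $j^2=\rho l^2p$. Over $\xi_0$ we get the cone over the intersection of this conic with a general one.
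\end{proof}

\begin{lemma}\label{lem:E}
The map $E\to W$ is a finite double cover, and $E$ is a del Pezzo surface of degree $6$ with $-K_E\sim H|_E$. If $r=2$, then $E$ is smooth. If $r=3$, its minimal resolution is the blow-up of $\PP^2$ in three collinear points.
\end{lemma}

\begin{proof}
For $r=2$, the surface $E$ is the pull-back, along the blow-up $(fs:ft:l)\colon W\to\PP^2$, of the double cover $\PP^1\times\PP^1\to\PP^2$ branched in the conic dual to $Q$. The centre of the blow-up is not on this conic, and the claims follow.

For $r=3$, complete the square in $p$, use $j^2=fq$, and change coordinates on $W$. The equations of $E$ become $j^2=fq$ and $p^2=(ls+ft^2)q$. So $q\neq0$ on $E$, and $E\to W$ is finite of degree two. The sections $(x_0,x_1,x_2,x_3)=(js,jt,p,qlt)$ define a birational morphism from $E$ to the normal surface
\[
\{x_0x_3=x_1(x_2^2-x_1^2)\}\subset\PP(1,1,1,2).
\]
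It is finite, since $\varphi|_E$ is given by $x_0^2,\ x_0x_1,\ x_1^2,\ x_2^2-x_1^2,\ x_3$. Hence it is an isomorphism. This surface is obtained from $\PP^2$ by blowing up the three points $x_0=x_1(x_2^2-x_1^2)=0$ and contracting the line through them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonGor}\eqref{N1}]
The ring $\sfC=\sfP_r/(\Phi_r,\Psi)$ is a complete intersection of dimension $5$. On the affine hypersurface $\Phi_r=0$, both the singular locus and the common zero locus of the forms of bidegree $(4,0)$ have dimension at most $3$. By Bertini's theorem and Serre's criterion, $\sfC$ is a normal domain. So is its subring of torus invariants $R=\sfA_r/(\Psi)$.

Let $m$ be divisible by $r$. Multiply each monomial of bidegree $(m,0)$ and third weight $k$ by $\rho^{\alpha m-k}$. The resulting sections of $m(H+\alpha E)$ define a morphism $\pi\colon\hX\to X$. It identifies $\hX\smallsetminus E$ with the complement of the zero locus of $R_1$. It contracts $E$ onto that locus, which is the conic $Q=0$ if $r=2$, and a point $o$ if $r=3$. By Lemma~\ref{lem:fibres}, the ring $R$ is therefore the anticanonical ring of $X$, and
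\begin{equation}\label{eq:L}
L:=\pi^*(-K_X)\sim_\QQ H+\alpha E,\qquad K_{\hX}+(1-\alpha)E=\pi^*K_X.
\end{equation}
So $X$ is a Fano $3$-fold. The divisor $rK_X$ is Cartier because $R_r$ has no base points. No smaller multiple is Cartier, because $A_X(E)=\alpha$. Now apply Proposition~\ref{prop:smoothing}.
\end{proof}

In particular $L^3=4$. If $r=3$, then $L|_E\equiv0$. If $r=2$, write $-K_E\sim G_1+G_2+G_3$, where the $G_i$ are the three conic classes and $G_1$ is the fibre of $\pi|_E$. Then $L|_E\equiv G_1$ and $E|_E\equiv-2(G_2+G_3)$.

\begin{proof}[Proof of Theorem~\ref{thm:nonGor}\eqref{N2}]
The anticanonical image of $X$ is $W$. Suppose that $-K_X\sim kD$ for a Weil divisor $D$. By Lemma~\ref{lem:wci} it is enough to show that $k=1$.

Let $r=2$, and write $\pi^*D=\widehat D+cE$ with $\widehat D$ integral. Intersecting with a component of a reducible fibre of $\pi|_E$ shows that $2c\in\ZZ$. A fibre $C$ of $\varphi$ has $E\cdot C=2$, so $\pi^*D\cdot C\in\ZZ$. As $L\cdot C=1$, we get $k=1$.

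Let $r=3$. Setting $q=1$ eliminates $f$, so $\Spec\sfA_3/(q-1)$ is the product of a line and a $3$-dimensional quadric cone. Hence $o\in X$ is the quotient of an isolated complete intersection singularity by $\ZZ/3\ZZ$, acting freely off the singular point. The link upstairs is simply connected~\cite{Hamm}, so $3D$ is Cartier. Each component of $\varphi^{-1}(\xi_0)$ has $L$-degree $\frac23\cdot\frac12=\frac13$, so again $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonGor}\eqref{N3}]
First we check that $X$ determines the bigraded ring $\sfC$. It determines $R$, and the ruling of $W$ determines $s/t$ up to a M\"obius transformation. The locus $s=t=0$ has codimension two in $\Spec\sfC$, so for $k\geq0$
\[
t^k\,\sfC_{(m,-k)}=\{h\in R_m\mid (s/t)^kh\in R_m\}.
\]
These pieces, together with $s$ and $t$, generate $\sfC$ inside $\operatorname{Frac}(R)[t^{\pm1}]$. The relations of $\sfC$ have no linear terms. Hence any isomorphism between two of our $3$-folds lifts to a bigraded automorphism of $\sfP_r$.

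Next, a general form $\Phi'$ of the same bidegree as $\Phi_r$ is equivalent to $\Phi_r$ under such an automorphism. Indeed, for $r=2$ every monomial of this bidegree is divisible by $fs$, $ft$ or $l$. For $r=3$ every monomial other than $j^2$ is divisible by $l^2$ or $f$.

It remains to count. The forms $\Phi'$ span a space of dimension $27$ for $r=2$ and $42$ for $r=3$. Modulo $\Phi'$, the forms of bidegree $(4,0)$ span a space of dimension $70$, by Proposition~\ref{prop:smoothing}. Adding up the dimensions of the graded pieces that contain the variables, we find that the automorphism group of $\sfP_r$ has dimension
\[
2+2+1+3+3\cdot15=53\qquad\text{or}\qquad 2+2+1+3+10+15+35=68.
\]
The $2$-dimensional grading torus acts trivially on ideals. So the number of moduli is at least $26+69-51=44$ for $r=2$, and $41+69-66=44$ for $r=3$.
\end{proof}

\subsection{K-stability of the general models}
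We use the following form of~\cite[Theorem~3.2]{AZ}; see~\cite[\S1.7]{Calabi} for the integral formulae. Let $(V,\Delta)$ be a projective klt pair of dimension $n$, and let $L$ be nef and big. Let $G$ be a normal $\QQ$-Cartier prime divisor that is Cartier or of plt type. Let $x\in G$ be a point near which $\Delta$ is a multiple of $G$ and $(V,G)$ is plt with zero different. Suppose that $L-\lambda G$ has a Zariski decomposition $P(\lambda)+N(\lambda)$ whenever it is big, with $G\not\subset\operatorname{Supp}N(\lambda)$. Then
\begin{equation}\label{eq:AZ}
\delta_x(V,\Delta;L)\geq\min\Big\{\frac{A_{V,\Delta}(G)}{S(L;G)},\ \inf_v\frac{A_G(v)}{S^G(v)}\Big\}.
\end{equation}
Here $v$ runs over the divisorial valuations on $G$ whose centre contains $x$, and
\[
S^G(v)=\int\Big(S\big(P(\lambda)|_G;v\big)+v\big(N(\lambda)|_G\big)\Big)\,d\mathfrak m,\qquad S(L;G)=\int\lambda\,d\mathfrak m,
\]
for the probability measure $d\mathfrak m=\frac n{L^n}(P(\lambda)^{n-1}\cdot G)\,d\lambda$. On a surface, put $h=P(\lambda)\cdot G$ and $n_x=\ord_xN(\lambda)|_G$. The formulae become
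\begin{equation}\label{eq:surface}
S(L;G)=\frac2{L^2}\int\lambda h\,d\lambda,\qquad S^G(x)=\frac2{L^2}\int h\Big(\frac h2+n_x\Big)d\lambda.
\end{equation}

\begin{lemma}\label{lem:onE}
Every divisorial valuation $v$ whose centre on $\hX$ lies in $E$ has $\beta_X(v)>0$.
\end{lemma}

\begin{proof}
For $\lambda=\alpha\theta$ with $\theta\in[0,1]$, the class $L-\lambda E\equiv(1-\theta)L+\theta H$ is nef. It has volume zero at $\theta=1$, so $S(L;E)<\alpha$. We claim that $S^E\leq A_E$.

If $r=2$, then $(L-\lambda E)|_E\equiv G_1+\theta(G_2+G_3)$. The surface $E$ is toric. The moment polygon of this class is a centrally symmetric hexagon, whose lattice widths between opposite edges are $1+\theta$, $1+\theta$ and $2\theta$. So every toric prime divisor has $S\leq1$. These divisors compute $\delta$ by~\cite[\S7]{BJ}. Thus $\delta\geq1$ for each $\theta>0$, and the claim follows by integration.

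If $r=3$, then $(L-\lambda E)|_E\equiv-\theta K_E$ and $d\mathfrak m=3\theta^2d\theta$. So $S^E=\frac34S(-K_E;\cdot)$, and we need $\delta(E)\geq\frac34$. This is one of the cases computed in~\cite{Denisova}; here is a direct check. Apply~\eqref{eq:surface} to the $(-2)$-curve $\ell$ on the minimal resolution. We have $h=2\lambda$ on $[0,1]$ and $h=3-\lambda$ on $[1,3]$, while $n_x\leq\max\{0,\lambda-1\}$. Hence $S(\ell)=\frac43$ and $S^\ell(x)\leq\frac{10}9$, so $\delta_x\geq\frac34$ along $\ell$. The translations of the affine plane act on the resolution, and every orbit closure meets $\ell$. By semicontinuity of log canonical thresholds the bound holds everywhere. This proves the claim.

Choose $\varepsilon>0$ with $\alpha-\varepsilon\geq S(L;E)$. Apply~\eqref{eq:AZ} to $G=E$ and the pair $(\hX,(1-\alpha+\varepsilon)E)$, at a point of the centre of $v$. We get $A_X(v)-\varepsilon v(E)\geq S(v)$, and $v(E)>0$.
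\end{proof}

\begin{lemma}\label{lem:offE}
We have $\delta_x(X)>1$ for every $x\in\hX\smallsetminus E$.
\end{lemma}

\begin{proof}
Let $C$ be the fibre of $\varphi$ through $x$. It has $k\in\{1,2,4\}$ components $C_i$, and we may assume that $x\in C_0$. Let $Y$ be the preimage of a general hyperplane section of $W$ through $\varphi(x)$. Along a reduced conic, $d\varphi$ has rank $2$ except at a node, where it has rank $1$. By Bertini's theorem, $Y$ is therefore smooth away from the singular point of $\hX$. It contains that point only if $k=4$. There it is given, in the orbifold coordinates, by an equation with non-degenerate quadratic part. So it has a $\frac14(1,1)$ point, and the four curves $C_i$ meet the exceptional $(-4)$-curve transversally in distinct points.

By~\eqref{eq:L}, the Zariski decomposition of $L-\lambda Y$ is $(1-\lambda)L+\lambda\alpha E$. So $S(L;Y)=\frac14$, and~\eqref{eq:AZ} gives
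\[
\delta_x(X)\geq\min\big\{4,\ \tfrac43\delta_x(Y;L|_Y)\big\}.
\]
By~\eqref{eq:AZ} on $Y$, it is enough to show that $S(L|_Y;C_0)$ and $S^{C_0}(x)$ are less than $\frac43$.

The curve $\Gamma=E\cap Y$ is integral by Bertini's theorem. On $Y$ we have $L\equiv3C+\alpha\Gamma$, $L^2=4$ and $\Gamma\cdot C_i=\frac2k$. For $r=2$ we have $L\cdot\Gamma=2$, hence $\Gamma^2=-8$. For $r=3$ we have $L\cdot\Gamma=0$, hence $\Gamma^2=-9$. Distinct components of $C$ have intersection number $1$ if $k=2$ and $\frac14$ if $k=4$, and $C\cdot C_i=0$.

These numbers determine the Zariski decomposition of $L-\lambda C_0$, which is big exactly for $\lambda<3$. If $r=2$, the curve $\Gamma$ enters the negative part at $\lambda=1$ for $k=1$, and at $\lambda=\frac54$ for $k=2$. If $r=3$, it enters at $\lambda=0$. The other components of $C$ enter at $\lambda=\frac12,\frac35,\frac65$ for $(r,k)=(2,2),(3,2),(3,4)$, respectively. The functions $h$ and $n_x$ are linear between the break points listed below. For $k=2$ we record the worst case, in which $x$ is the node. The last two columns come from~\eqref{eq:surface}.
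\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c||c|c|c||c|c|}
\hline
r&k&\lambda&h&n_x&S(L|_Y;C_0)&S^{C_0}(x)\\ \hline\hline
2&1&0,\ 1,\ 3&1,\ 1,\ 0&0,\ 0,\ 0&\frac{13}{12}&\frac5{12}\\ \hline
2&2&0,\ \frac12,\ \frac54,\ 3&\frac12,\ 1,\ 1,\ 0&0,\ 0,\ \frac34,\ 3&\frac{227}{192}&\frac{77}{64}\\ \hline
3&1&0,\ 3&\frac43,\ 0&0,\ 0&1&\frac49\\ \hline
3&2&0,\ \frac35,\ 3&\frac23,\ \frac65,\ 0&0,\ 0,\ 3&\frac{11}{10}&\frac{257}{225}\\ \hline
3&4&0,\ \frac65,\ 3&\frac13,\ \frac65,\ 0&0,\ 0,\ 0&\frac{13}{10}&\frac{37}{90}\\ \hline
\end{array}
\]
Every entry in the last two columns is at most $\frac{13}{10}<\frac43$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonGor}\eqref{N4}]
The centre on $\hX$ of a divisorial valuation either lies in $E$ or contains a point outside $E$. In both cases $\beta>0$, by Lemmas~\ref{lem:onE} and~\ref{lem:offE}.
\end{proof}

%-------------------------------------------------------------------------------
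\section{The boundary of K-moduli}\label{sec:moduli}
%-------------------------------------------------------------------------------
\subsection{Limits with canonical singularities}
The base point case of the next result is a variant of the classification in~\cite{JR}. We include a proof because we need the equation~\eqref{eq:Xg}.

\begin{prop}\label{prop:canonical}
Let $X$ be a K-semistable Fano $3$-fold with canonical singularities that is smoothable to a quartic $3$-fold. Then $X$ is a $(2,4)$-complete intersection in $\PP(1^5,2)$, or $X\cong X_g$ for some $g\in\bV$.
\end{prop}

\begin{proof}
Put $L=-K_X$. By Kawamata--Viehweg vanishing, the anticanonical ring $R$ is Gorenstein with Hilbert series $(1-T^4)/(1-T)^5$. Reid's Riemann--Roch formula~\cite{YPG}, on a crepant terminal model with basket $\{(b_i,r_i)\}$, reads
\[
5=h^0(L)=\tfrac12L^3+3-\sum_i\frac{b_i(r_i-b_i)}{2r_i}.
\]
So the basket is empty, and $X$ is Gorenstein.

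Suppose that $|L|$ is free. The quotient of $R$ by four general linear forms is an Artinian Gorenstein ring with Hilbert function $1,1,1,1$. It is therefore $\CC[x]/(x^4)$, or $\CC[x,y]/(x^2,y^2)$ with $\deg y=2$. Lifting generators and relations shows that $X$ is a $(2,4)$-complete intersection.

Suppose from now on that $|L|$ is not free. A general $\Sigma\in|L|$ is a K3 surface with Du Val singularities. Moreover $L|_\Sigma\sim3F_\Sigma+\sigma$, where $|F_\Sigma|$ is an elliptic pencil and the section $\sigma$ is the base curve of $|L|$. Both $\Sigma$ and $X$ are smooth along $\sigma$. For these results of Reid, Shokurov, Saint-Donat and Shin, see~\cite[\S\S2--3]{JR}. The anticanonical image of $X$ has a twisted cubic as its general hyperplane section, so it is a cubic scroll or a cone. Its rulings define a pencil $|F|$ on $X$ without fixed components.

For general $F$ we have $F|_\Sigma=F_\Sigma+c\sigma$ with $c\in\ZZ_{\geq0}$. Two rulings lie in a hyperplane, so $F_\Sigma+(1-2c)\sigma$ is an effective class. Intersecting with $F_\Sigma$ gives $c=0$. Hence the base locus of $|F|$ misses the ample divisor $\Sigma$, and it is finite. The normalised graph $\varpi\colon\tX\to\PP^1$ of the pencil is thus small over $X$, and $-K_{\tX}=L$ is $\varpi$-ample.

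Let $\cR=\bigoplus_m\varpi_*\cO(mL)$. We have $R^1\varpi_*\cO(mL)=0$ for $m\geq0$. So the quotient of $\cR$ by the equation of $\Sigma$ is the Weierstrass algebra $\bigoplus_m\varpi_*\cO_\Sigma(m\sigma)\otimes\cO(3m)$. Locally on $\PP^1$, the algebra $\cR$ therefore has generators of degrees $1,1,2,3$ and a single relation, which can be written as
\[
y^2=u^3+a_4u+a_6,\qquad a_i\in\Sym^i\cR_1.
\]
This form determines $u$ and $y$ up to units. They span line bundles on $\PP^1$, of degrees $2L\cdot\sigma=2$ and $3L\cdot\sigma=3$. The bundle $\cR_1$ is an extension of $\cO(3)$ by $\cO$.

If $\cR_1\cong\cO(1)\oplus\cO(2)$, then $\cR$ is generated by ample bundles, so $\tX=X$. Then $F$ is a Cartier divisor with $F\cdot L^2=1$. It extends to the smoothing, since $H^2(\cO_X)=0$. But every divisor on a smooth quartic $3$-fold has degree divisible by $4$. Hence $\cR_1\cong\cO(3)\oplus\cO$, and in the variables of~\S\ref{sec:equations} the relation reads
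\[
y^2=u^3+e^2\big(g_0w^4+g_3ew^3+g_2w^2u+g_5ewu+g_6e^2w^2+g_8e^2u+g_9e^3w+g_{12}e^4\big).
\]
Thus $X$ is a double cover of the toric $3$-fold $Z$ of~\S\ref{sec:Kgor}. If $g_0=0$, the branch divisor has multiplicity $3$ along the line $e=u=0$ in the birational chart $s=w=1$. The blow-up of this line has $A=\frac12$ and, by~\eqref{eq:means}, $S=\bar a+\bar d=\frac{19}{32}$. This contradicts K-semistability. So $g_0\neq0$, and a change of the variable $w$ makes $g_0=1$ and $g_3=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
By Theorem~\ref{thm:Gor}, the family $\{X_g\}$ defines a $\GL_2$-invariant morphism from the semistable locus of $\bV$ to $M$. It descends to the projective variety $\PP(\bV)/\!\!/\SL_2$, of dimension $48-4=44$. The induced morphism is injective by Theorem~\ref{thm:Gor}\eqref{G3} and~\eqref{G4}. Let $\sD_1$ be its image. Every point of $M$ is smoothable to a quartic, so Theorem~\ref{thm:B} follows from Theorem~\ref{thm:Gor} and Proposition~\ref{prop:canonical}.

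For $r=2,3$, Theorem~\ref{thm:nonGor} gives a morphism to $M$ from an open subset of the space of forms $\Psi$. The closure $\sD_r$ of its image is irreducible of dimension at least $44$. It differs from $M$, because its general member is singular. This proves Theorem~\ref{thm:A}.
\end{proof}

\begin{remark}\label{rmk:Xu}
The last example in~\cite{ACKLP} concerns the K-polystable quadruple cyclic covers $Y$ of the $3$-fold $X_u$ of~\cite{ADL}, branched along an anticanonical surface $\Sigma$. For general $\Sigma$ the pair $(X_u,\Sigma)$ is plt, and $\Sigma$ is a unigonal K3 surface of degree $4$. The ramification divisor then makes $Y$ into a plt pair with trivial log canonical class, so $Y$ is canonical. The system $|{-K_Y}|$ has base points, because its restriction to $\Sigma$ does. By the proof of Proposition~\ref{prop:canonical}, we have $Y\in\sD_1$. As $\sD_1$ is closed, all these covers lie in $\sD_1$, and none is a weighted complete intersection.
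\end{remark}

\subsection{Further discussions}\label{sec:further}
A full description of $M$ remains open. We have not decided which singular $(2,4)$-complete intersections are K-polystable, and we have described only the general members of $\sD_2$ and $\sD_3$. Theorem~\ref{thm:B} shows that any new type of limit outside $\sD_1$ has non-canonical singularities. Our three divisors come from the representations $V_3$, $V_1^{\oplus3}$ and $V_2\oplus V_1$, that is, from the three partitions of the degree of the scroll. We do not know whether $M$ contains another prime divisor whose general member is not a $(2,4)$-complete intersection.

\begin{thebibliography}{99}

\bibitem{ACKLP} H.~Abban, I.~Cheltsov, A.~Kasprzyk, Y.~Liu and A.~Petracci, \emph{On K-moduli of quartic threefolds}, arXiv:2210.14781.

\bibitem{AZ} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

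\bibitem{Calabi} C.~Araujo, A.-M.~Castravet, I.~Cheltsov, K.~Fujita, A.-S.~Kaloghiros, J.~Martinez-Garcia, C.~Shramov, H.~S\"u\ss{} and N.~Viswanathan, \emph{The Calabi problem for Fano threefolds}, Cambridge University Press, 2023.

\bibitem{ADL} K.~Ascher, K.~DeVleming and Y.~Liu, \emph{K-stability and birational models of moduli of quartic K3 surfaces}, Invent. Math. \textbf{232} (2023), 471--552.

\bibitem{BJ} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem{Denisova} E.~Denisova, \emph{$\delta$-invariants of Du Val del Pezzo surfaces of degree $\geq4$}, arXiv:2304.11412.

\bibitem{DLT} K.~DeVleming, J.~Li and S.~Torres, \emph{Weighted projective degenerations of $\PP^n$}, arXiv:2606.21660.

\bibitem{Fujita} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\QQ$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 309--338.

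\bibitem{GY} J.~H.~Grace and A.~Young, \emph{The algebra of invariants}, Cambridge University Press, 1903.

\bibitem{Hamm} H.~Hamm, \emph{Lokale topologische Eigenschaften komplexer R\"aume}, Math. Ann. \textbf{191} (1971), 235--252.

\bibitem{JR} P.~Jahnke and I.~Radloff, \emph{Gorenstein Fano threefolds with base points in the anticanonical system}, Compos. Math. \textbf{142} (2006), 422--432.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem{Li} C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

\bibitem{LiuXu} Y.~Liu and C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem{LZ} Y.~Liu and Z.~Zhu, \emph{Equivariant K-stability under finite group action}, Internat. J. Math. \textbf{33} (2022), 2250007.

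\bibitem{Popov} V.~L.~Popov, \emph{Contraction of the actions of reductive algebraic groups}, Math. USSR-Sb. \textbf{58} (1987), 311--335.

\bibitem{YPG} M.~Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. \textbf{46}, Part~1 (1987), 345--414.

\bibitem{Shah} J.~Shah, \emph{Degenerations of K3 surfaces of degree 4}, Trans. Amer. Math. Soc. \textbf{263} (1981), 271--308.

\bibitem{Slodowy} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.

\bibitem{Xu} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge University Press, 2025.

\bibitem{XZ} C.~Xu and Z.~Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\bibitem{Zhuang} Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021), 195--223.

\end{thebibliography}

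\end{document}
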